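\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{{\rm U}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\As}{{\rm As}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\ww}{\mathfrak{w}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
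\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[Periods: the non-tempered case]{Periods on Unitary Groups:\\ the non-tempered case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gan, Gross and Prasad have conjectured that, for a relevant pair of A-parameters, the non-vanishing of a period integral is decided by local conditions and by certain central L-values. We prove a criterion of this form for all cuspidal representations of $\U_n\times\U_{n+1}$ with relevant A-parameters. The L-values are the predicted ones. The local condition is different, and an example on $\U_2\times \U_3$ shows that the conjecture is false unless it is changed. The proof rests on a lifting, defined place by place, which inverts the highest automorphic descent.
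\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E/F$ be a quadratic extension of number fields, and let $V\subset W$ be Hermitian spaces over $E$ of dimensions $n$ and $n+1$. Let $\pi$ and $\sigma$ be irreducible cuspidal representations of $\U(V)$ and $\U(W)$, with A-parameters $M$ and $N$. This paper is concerned with the period
\[ \cP(\varphi,\varphi')=\int_{[\U(V)]}\varphi(h)\,\overline{\varphi'(h)}\,dh, \qquad \varphi\in\pi,\ \varphi'\in\sigma. \]
When $M$ and $N$ are generic, the criterion for its non-vanishing proposed in \cite{GGP1} has been established by the relative trace formula \cite{Zh,BLZZ,BCZ}.

In \cite{GGP2}, Gan, Gross and Prasad extended their conjecture to all A-parameters. The pair $(M,N)$ is {\bf relevant} if one can write
\begin{equation}\label{E:rel}
M=\bigoplus_{i\in I}\tau_i\boxtimes[m_i],\qquad N=\bigoplus_{i\in I}\tau_i\boxtimes[n_i],\qquad |m_i-n_i|=1.
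\end{equation}
Here $\tau_i$ is a cuspidal representation of $\GL_{d_i}(\A_E)$, $[b]$ is the irreducible $b$-dimensional representation of $\SL_2(\C)$, and $[0]=0$. A pair of indices $(i,j)$ is {\bf special} if $(m_i,n_i)=(n_j,m_j)$. For a relevant pair, \cite[Conjecture 9.1 and Theorem 9.7]{GGP2} predict that $\cP\neq0$ exactly when $\Hom_{\U(V_v)}(\sigma_v,\pi_v)\ne0$ for all $v$ and $L(1/2,\tau_i\times\tau_j^\vee)\neq0$ for all special pairs.

For general linear groups, the $p$-adic conjecture of \cite{GGP2} has since been proved by Chan \cite{Ch} and the global one by Boisseau \cite{Bo}. For $p$-adic classical groups, Chen, Chong and Wang \cite{CCW} have found the distinguished member of the L-packet of a relevant pair. Much less is known globally for classical groups. There are examples of low rank \cite{GeRS,GG,GS}, the periods of $\SO_{2n}$ against the trivial representation of $\SO_3$ \cite{HK}, and the cases which come from automorphic descent \cite{GRS,GJS,JZ2}. Our main result applies to every relevant pair.

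\begin{thm}\label{T:main}
Let $\pi$ and $\sigma$ be irreducible cuspidal representations of $\U(V)$ and $\U(W)$ whose A-parameters form a relevant pair \eqref{E:rel}. Then $\cP\neq0$ if and only if the following two conditions hold:
\begin{enumerate}
\item $L(1/2,\tau_i\times\tau_j^\vee)\neq0$ for every special pair $(i,j)$;
\item $(\pi_v,\sigma_v)$ is coupled for every place $v$ of $F$.
\end{enumerate}
\end{thm}

The notion of a {\bf coupled pair} is given in Definition \ref{D:coupled}. It is purely local: it involves only $\pi_v$, $\sigma_v$ and the triples $(\tau_{i,v},m_i,n_i)$. An explicit integral transform attaches to $\sigma_v$ a representation $\sigma_v^+$ of a larger unitary group, and one asks that a constituent of $\sigma_v^+$ be reached from $\pi_v$ by normalized intertwining operators. We show in \S\ref{S:good} that condition (2) may be omitted at split places, and at unramified places of residue characteristic $>10n+6$. If there are no other places, the period is therefore governed by the L-values alone, as conjectured. In general (2) cannot be replaced by the non-vanishing of the local Hom spaces: in \S\ref{S:example} we give a pair which meets all the conditions of \cite[Conjecture 9.1]{GGP2} and whose period is zero.

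The harder half of Theorem \ref{T:main} is to produce a nonzero period. This comes from Theorem \ref{T:lift}, which is of interest in itself. Put
\[ N^+=\bigoplus_{i\in I}\tau_i\boxtimes[n_i+1],\qquad r=\sum_{i\in I}d_i. \]
That theorem says that every constituent of $\otimes_v\sigma_v^+$ occurs in the discrete spectrum, with A-parameter $N^+$, and that its Bessel coefficient of codimension $r$ contains $\sigma$. No condition on L-values or root numbers is needed for this.

There is a second way to reach the parameter $N^+$. One starts from $\pi$ and takes residues of Eisenstein series, replacing $[m_i]$ by $[m_i+2]$ whenever $n_i>m_i$. The global obstructions to doing so are exactly the L-values of the special pairs. Under (1) and (2), the two constructions give isomorphic representations, and by multiplicity one they give the same space of functions. An Eisenstein series built from $\pi$ then has a nonzero Bessel period against $\sigma$, and this period unfolds to $\cP$.

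The argument owes much to earlier work. Automorphic descent is due to Ginzburg, Rallis and Soudry \cite{GRS}. The idea of recovering a representation by descending twice from a residue built on it goes back to Ginzburg, Jiang and Soudry \cite{GJS}, and was extended by Liu \cite{Liu}; these papers treat symplectic and metaplectic groups and a single $\tau$. The definition of $\sigma_v^+$ is modelled on the explicit local descent of Lapid and Mao \cite{LM}. The passage between periods of cusp forms and periods of residues is the method of Ginzburg, Jiang and Rallis \cite{GJR} and of Jiang and Zhang \cite{JZ2}. We compare Fourier coefficients by the deformation method of Gomez, Gourevitch and Sahi \cite{GGS}, and we normalize intertwining operators by A-parameters, as M{\oe}glin does \cite{M2,M3}.

Like \cite{GGP2}, we take the endoscopic classification as known. We assume relevance rather than deduce it, and we do not treat regularized periods. We also leave open the description of coupled pairs, at the remaining non-split places, in terms of characters of component groups.

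We study the residues in \S\ref{S:res}, construct the lifting in \S\ref{S:descent} and prove Theorem \ref{T:main} in \S\ref{S:global}. Two technical proofs are postponed to \S\ref{S:fourier} and \S\ref{S:inter}.

\section{Notation and Preliminaries}\label{S:not}

Let $\A$ be the ring of ad\`eles of $F$, fix a nontrivial character $\psi$ of $F\backslash\A$, and write $[G]=G(F)\backslash G(\A)$. For a Hermitian space $V$, let $V_a$ be the sum of $V$ and $a$ hyperbolic planes, and let $P_a\subset\U(V_a)$ be the parabolic subgroup with Levi factor $\GL_a(E)\times\U(V)$. We write $\tau^s=\tau|\det|_E^s$, and use $\times$ and $\rtimes$ for normalized induction. Archimedean representations are taken in their Casselman--Wallach form, and we pass to $K$-finite vectors when speaking of constituents.

Cuspidal representations $\tau$ of $\GL_d(\A_E)$ are normalized to be trivial on the positive real scalars. Their local components are irreducible products $\delta_1^{e_1}\times\cdots\times\delta_k^{e_k}$, with $\delta_j$ square-integrable and $|e_j|<1/2$. Hence the local Rankin--Selberg and Asai factors are finite for ${\rm Re}\,s\geq1$. Global L-functions are complete unless they carry a superscript $S$. The function $L(s,\tau\times\tau'^\vee)$ has no zeros outside $0<{\rm Re}\,s<1$. It is entire unless $\tau\cong\tau'$, when it has simple poles at $0$ and $1$. We abbreviate $L_{ij}(s)=L(s,\tau_i\times\tau_j^\vee)$, which is symmetric in $i,j$ for conjugate selfdual $\tau_i,\tau_j$.

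\subsection*{A-parameters}
A {\em list} for $V$ is a sequence of distinct pairs $(\tau_1,b_1),\dots,(\tau_k,b_k)$ with $b_1\geq\dots\geq b_k\geq0$, in which $\tau_i$ is a conjugate selfdual cuspidal representation of $\GL_{d_i}(\A_E)$ and $L(s,\tau_i,\As^{(-1)^{\dim V+b_i}})$ has a pole at $s=1$. If $\sum d_ib_i=\dim V$, it defines a discrete A-parameter $M=\oplus\,\tau_i\boxtimes[b_i]$, to which the pairs with $b_i=0$ contribute nothing. Put
\[ \lambda(M)=\sum_{b_i>0}\left(\tau_i^{(b_i-1)/2}+\tau_i^{(b_i-3)/2}+\dots+\tau_i^{-(b_i-1)/2}\right),\]
and let $\mu(\tau,x)$ be the multiplicity of $\tau^x$ in this formal sum. For $b>0$, the multiplicity of $\tau\boxtimes[b]$ in $M$ is
\begin{equation}\label{E:mult} \mu(\tau,(b-1)/2)-\mu(\tau,(b+1)/2).\end{equation}
We call $\sum_{b_i>0}d_i$ the {\em depth} of $M$. It equals $\sum_\tau d_\tau(\mu(\tau,0)+\mu(\tau,1/2))$. Finally, put $M^-=\oplus_{b_i>0}\,\tau_i\boxtimes[b_i-1]$.

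We use the following facts about the discrete spectrum of $\U(V)$.
\begin{itemize}
\item[(C1)] Each irreducible summand $\pi$ has a discrete A-parameter $M$, which gives its Satake parameters at almost all places.
\item[(C2)] Each $\pi$ occurs with multiplicity one.
\item[(C3)] For given $M$ and $v$, only finitely many $\pi_v$ occur. If $v$ is split, or if $v\nmid2$ and $\U(V_v)$, $M_v$ and $\pi_v$ are unramified, then $\pi_v$ has the L-parameter attached to $M_v$.
\item[(C4)] $M$ is determined by its localizations at almost all split places.
\end{itemize}
For quasi-split groups, (C1)--(C3) follow from \cite{Mok} and the multiplicity-freeness of local packets \cite{M1,MR}. They pass to every $\U(V)$ by theta lifting in the stable range, which does not decrease discrete multiplicities \cite{Li}; see \cite[Theorem 2.1 and \S5]{CZ}. Our results inherit the dependence of \cite{Mok} on the twisted weighted fundamental lemma. For (C4), the localization at a split place determines that of $\boxplus_{b_i=b}\tau_i$ for each $b>0$, and an isobaric representation is determined by almost all places of degree one over $F$ \cite[Theorem A]{Ra}.

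By (C2), an irreducible summand of the discrete spectrum is contained in any subrepresentation to which it is not orthogonal.

\subsection*{Negative forms}
The cuspidal components of an automorphic form $\varphi$ on $\U(V)$ are finite sums of vectors in representations $\tau_1^{x_1}\times\cdots\times\tau_t^{x_t}\rtimes\pi_0$, with $\tau_j$ and $\pi_0$ cuspidal, multiplied by polynomials in the functions $\log|\det|$. We call the $\tau_j^{x_j}$ the {\em exponents} of $\varphi$. We say that $\varphi$ is {\em negative} if all its exponents have ${\rm Re}\,x_j<0$. Cusp forms are negative, and negative forms are square-integrable \cite[I.4.11]{MW2}. An irreducible negative representation has a single cuspidal support, so its strings of exponents are permutations of one another.

Let $\varphi$ be negative with parameter $M$. Decompose its constant term $\varphi_{P_a}$ according to the cuspidal support $\{\tau_j^{x_j}\}$ on $\GL_a$, which we call the {\em linear support}. On the unitary factor each piece is negative, and by strong multiplicity one its parameter $M_1$ satisfies
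\begin{equation}\label{E:lambda}\lambda(M)=\lambda(M_1)+\sum_j(\tau_j^{x_j}+\tau_j^{-x_j}).\end{equation}
In particular every $x_j$ lies in $\{-1/2,-1,-3/2,\dots\}$, and $M_1$ and the linear support determine each other.

\subsection*{Iterated limits}
Let $\Phi$ be meromorphic near $s^0\in\C^t$, and put $z_i=s_i-s_i^0$. Take the leading Laurent coefficient of $\Phi$ in $z_1$, then the leading coefficient of that in $z_2$, and so on. The successive orders form a vector $\nu(\Phi)\in\Z^t$, and we order $\Z^t$ lexicographically. We have $\nu(\Phi)\geq0$ exactly when one can set $z_1=0$, then $z_2=0$, and so on. We denote the result by $\lim\Phi$; it is nonzero exactly when $\nu(\Phi)=0$. The order $\nu$ is additive on products. The same definitions apply to meromorphic families of continuous linear maps, and their order can be computed on $K$-finite vectors.

\section{Residues of Eisenstein Series}\label{S:res}

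In this section $W$ is any Hermitian space, and $\sigma$ is an irreducible negative representation of $\U(W)$ with parameter $N$. Let $\tau$ be a conjugate selfdual cuspidal representation of $\GL_d(\A_E)$ and let $s_0\in\frac12\Z$ be positive. We write $E(f,s)$ for the Eisenstein series on $\U(W_d)$ attached to $\tau^s\rtimes\sigma$. For Eisenstein series with non-cuspidal data, and for their constant terms, see \cite{BL}.

\begin{lemma}\label{L:simple}
If $s_0=1/2$, assume that $\tau^{-1/2}$ is not an exponent of $\sigma$. Then $E(f,s)$ has at most a simple pole at $s_0$. The space $R(\sigma)$ of residues is negative, and its exponents are those of $\sigma$ together with $\tau^{-s_0}$.
\end{lemma}

\begin{proof}
The cuspidal components of $E(f,s)$ arise from those of $\sigma$ by inserting $\tau^s$ or $\tau^{-s}$ into the string of exponents, by means of a standard intertwining operator. The operator which inserts $\tau^s$ is composed of operators $\tau^s\times\tau'^x\to\tau'^x\times\tau^s$ and their derivatives. These are holomorphic for ${\rm Re}(s-x)\geq1$, except when $s-x=1$ and $\tau'\cong\tau$ \cite{MW1}, and we have excluded this at $s_0$. So every Laurent coefficient $E_{-j}$ with $j\geq1$ is negative, with the stated exponents.

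A suitable Casimir element $\Delta$ acts on $\tau^s\rtimes\sigma$ by $s^2-s_0^2$. If the pole had order $e\geq2$, then $\Delta E_{1-e}=2s_0E_{-e}\ne0$ and $\Delta^2E_{1-e}=0$. This is impossible, because $\Delta$ acts semisimply on square-integrable automorphic forms.
\end{proof}

The next lemma says that taking the residue is adjoint to taking the constant term.

\begin{lemma}\label{L:adj}
Assume in addition that every exponent $\tau'^x$ of $\sigma$ has $x\leq-s_0$. Let $\varphi$ be a negative form on $\U(W_d)$, each of whose strings of exponents consists of those of $\sigma$ and $\tau^{-s_0}$. Let $\varphi_0$ be the part of $\varphi_{P_d}$ with linear support $\{\tau^{-s_0}\}$. Then the polynomial
\[ p(t)=\delta_{P_d}(a_t)^{-1}\int_K\int_{[\GL_d]^1\times[\U(W)]}(f_{s_0}\overline{\varphi_0})(a_tmk)\,dm\,dk,\]
where $a_t$ is the positive scalar with $|\det a_t|=e^t$, is constant. It is a fixed nonzero multiple of $\langle\Res_{s_0}E(f,s),\varphi\rangle$.
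\end{lemma}

\begin{proof}
Let $s<s_0$ be real and close to $s_0$. On adding a string of exponents of $E(f,s)$ to one of $\varphi$, we get a vector whose coordinates are all at most $s-s_0<0$. By the estimates of \cite[I.4.1]{MW2}, the integral $\langle E(f,s),\varphi\rangle$ converges absolutely. It is zero, since the two forms have different Hecke eigenvalues. Inserting the inversion formula for truncation \cite[Lemma 1.5]{Ar}, we obtain
\[ 0=\sum_Q\int_{T+\mathfrak a_Q^+}\left\langle\Lambda^{T,Q}E(f,s)_Q(e^H\,\cdot),\ \varphi_Q(e^H\,\cdot)\right\rangle\delta_Q(e^H)^{-1}\,dH. \]
Here $Q$ runs over the standard parabolic subgroups and $\mathfrak a_Q^+$ is the positive chamber.

Each integrand is a finite sum of exponentials times polynomials. Such a term is integrable if, for each $P_a\supset Q$, the sum of the first $a$ coordinates of its exponent is negative. At $s=s_0$ this sum is at most $-2as_0$ if $\tau^s$ does not occur among these coordinates, and at most $-2(a-d)s_0$ if it does. So the only terms which fail to converge uniformly near $s_0$ are those in which $Q\subset P_d$ and the constant term of the section $f_s$ is paired with that of $\varphi_0$. These terms do not involve the pole of $E(f,s)$. Hence, by the inversion formula again, the sum of all the other terms is meromorphic near $s_0$ with polar part $\langle\Res_{s_0}E(f,s),\varphi\rangle/(s-s_0)$.

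In the exceptional terms, the first coordinate $t$ of $H$ runs over a half-line whose endpoint depends on the other coordinates. The integrand decays exponentially in those coordinates, so moving the endpoint to $0$ changes the integral by a function holomorphic at $s_0$. After this change, the inversion formula on $\U(W)$ sums the exceptional terms to a positive multiple of $\int_0^\infty e^{(s-s_0)t}p(t)\,dt$. The lemma follows on comparing polar parts.
\end{proof}

Now let $(\tau_i,b_i)_{i\leq k}$ be a list for $W$ such that
\begin{equation}\label{E:star}\tau_i^{-1/2}\text{ is not an exponent of }\sigma\text{ if }b_i=0.\end{equation}
Put $s_i^0=(b_i+1)/2$. For $t\leq k$, consider the Eisenstein series $E(f,s)$ attached to
\[ \cI_t(s)=\tau_t^{s_t}\times\cdots\times\tau_1^{s_1}\rtimes\sigma.\]
By induction in stages and Lemma \ref{L:simple}, the limit
\[ \cR f=\lim\, z_1\cdots z_t\,E(f,s) \]
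exists. The image of $\cR$ is the negative representation obtained from $\sigma$ by applying $R$ successively for $\tau_1,\dots,\tau_t$.

Put $a=d_1+\dots+d_t$. For a form $\varphi$ on $\U(W_a)$, let $J\varphi$ be the Whittaker coefficient along $\GL_a$ of $\varphi_{P_a}$, viewed as a function on $[\U(W)]$. Its local counterpart
\[ \Lambda_{t,v}(s):\cI_{t,v}(s)\longrightarrow\sigma_v\]
is the standard intertwining operator to $\tau_{1,v}^{-s_1}\times\cdots\times\tau_{t,v}^{-s_t}\rtimes\sigma_v$, followed by the Jacquet integral on $\GL_a$.

If $N=\oplus_j\tau_j\boxtimes[b_j]$, we put
\[ c(s,\tau,N)=\frac{L(2s,\tau,\As^\epsilon)}{L(2s+1,\tau,\As^\epsilon)}\prod_j\frac{L(1+s-s_j^0,\tau\times\tau_j^\vee)}{L(s+s_j^0,\tau\times\tau_j^\vee)},\qquad\epsilon=(-1)^{\dim W}.\]
The product over $j$ equals $L(s,\tau\times N^\vee)/L(s+1,\tau\times N^\vee)$.

\begin{prop}\label{P:whit}
Suppose that the list satisfies \eqref{E:star} and that $N=\oplus_{i\leq k}\tau_i\boxtimes[b_i]$. Then $\Lambda_{t,v}=\lim\Lambda_{t,v}(s)$ exists and is nonzero, for every $t$ and every $v$. The projection of $J\cR f$ to $\sigma$ is a nonzero multiple of $\otimes_v\Lambda_{t,v}(f_v)$, where almost all factors are rescaled to preserve spherical vectors.
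\end{prop}

\begin{proof}
The constant term of $E(f,s)$ along $P_a$ is a finite sum. In each summand, some of the $\tau_i^{\pm s_i}$ are placed in $\GL_a$, and the rest of $\GL_a$ is filled by a constant term of $\sigma$. Let $T(f,s)$ be the summand in which all the $\tau_i^{-s_i}$ are placed in $\GL_a$.

We claim that no other summand has linear support $\{\tau_i^{-s_i^0}\}_{i\leq t}$ at $s^0$. Otherwise a constant term of $\sigma$ has linear support $\{\tau_i^{-s_i^0}\}_{i\in I'}$ with $I'$ nonempty. Choose $i\in I'$ with $b_i$ minimal. By \eqref{E:star}, $b_i>0$. By \eqref{E:mult} and \eqref{E:lambda}, the parameter on the unitary factor then contains $\tau_i\boxtimes[b_i]$ twice, contrary to (C1).

Unramified Hecke operators therefore separate $T(f,s)$ from the other summands near $s^0$. So $\lim z_1\cdots z_tT(f,s)$ exists, and is the part of $(\cR f)_{P_a}$ with this linear support. By \eqref{E:lambda}, the other parts are orthogonal to $\sigma$.

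By the formulas of Gindikin--Karpelevich and Casselman--Shalika, the Whittaker coefficient of $T(f,s)$ is $\kappa^S(s)\otimes_{v\in S}\Lambda_{t,v}(s)f_v$ for large $S$, where
\begin{equation}\label{E:kappa}
\kappa(s)=\prod_{i\leq t}\Big(c(s_i,\tau_i,N)\prod_{j<i}\frac{L_{ij}(s_i+s_j)}{L_{ij}(1+s_i+s_j)\,L_{ij}(1+s_i-s_j)}\Big).
\end{equation}
Once we set $s_j=s_j^0$ for $j<i$, the $i$-th factor becomes
\[ \frac{L(2s_i,\tau_i,\As^\epsilon)}{L(2s_i+1,\tau_i,\As^\epsilon)}\ \prod_{j=i}^k\frac{L_{ij}(1+s_i-s_j^0)}{L_{ij}(s_i+s_j^0)}\ \prod_{j<i}\frac1{L_{ij}(1+s_i+s_j^0)}.\]
Because the $b_j$ decrease, every argument here is $\geq1$ at $s_i=s_i^0$. The expression has a simple pole there, which comes from $j=i$ if $b_i>0$ and from the Asai factor if $b_i=0$. Its local factors are finite and nonzero. Hence $\nu(z_1\cdots z_t\kappa^S)=0$, and so $\sum_{v\in S}\nu(\Lambda_{t,v}(s))\geq0$.

On the other hand, $\Lambda_{t,v}(s)$ is an integral over the open Bruhat cell. On sections with compact support in that cell it is entire, and it can be made nonzero at $s^0$. Thus each $\nu(\Lambda_{t,v}(s))$ is $\leq0$, and so all of them are $0$.
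\end{proof}

Central values appear when one enlarges a summand of $N$ without first enlarging the longer ones. Let $\cM_v(s):\tau_v^s\rtimes\sigma_v\to\tau_v^{-s}\rtimes\sigma_v$ be the standard intertwining operator, and put
\begin{equation}\label{E:norm}\cN_v(s)=c_v(s,\tau,N)^{-1}\cM_v(s).\end{equation}

\begin{prop}\label{P:step}
Let $N=\oplus_j\tau_j\boxtimes[b_j]$, let $(\tau,b)$ be one of the pairs $(\tau_j,b_j)$, possibly with $b=0$, and put $s_0=(b+1)/2$. Assume that $\tau\boxtimes[b+2]\not\subset N$. Assume also that every exponent $\tau'^x$ of $\sigma$ has $x\leq-s_0$ and differs from $\tau^{-s_0}$.
\begin{enumerate}
\item[(a)] For every $v$, the operator $\cN_v(s)$ is holomorphic at $s_0$.
\item[(b)] If $L(1/2,\tau\times\tau_j^\vee)=0$ for some $j$ with $b_j=b+1$, then $R(\sigma)=0$. Otherwise $R(\sigma)\cong\otimes_v{\rm Im}\,\cN_v(s_0)$.
\end{enumerate}
\end{prop}

Statements of this kind are due to M{\oe}glin \cite{M2,M3}. Since we need (a) for unitary groups at all places, we prove it in \S\ref{S:inter}.

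\begin{proof}[Proof of (b)]
As $\tau^{-s_0}$ is not an exponent of $\sigma$, the part of the constant term of $\Res_{s_0}E(f,s)$ with linear support $\{\tau^{-s_0}\}$ is $\Res_{s_0}\cM(s)f$. If this part vanishes, then Lemma \ref{L:adj} shows that the residue has norm zero. So $R(\sigma)$ is isomorphic to the image of $\Res_{s_0}\cM(s)$. Now $\cM(s)=c(s,\tau,N)\otimes_v\cN_v(s)$. Since $\tau\boxtimes[b+2]\not\subset N$, the function $(s-s_0)c(s,\tau,N)$ is holomorphic at $s_0$, and its value is a nonzero multiple of $\prod_{b_j=b+1}L(1/2,\tau\times\tau_j^\vee)$.
\end{proof}

\section{Automorphic Descent and Its Inverse}\label{S:descent}

Let $C$ be a Hermitian space of odd dimension $r=2l+1$ and Witt index $l$, and let $C^-$ be the same space with the opposite form. Fix a principal $\mathfrak{sl}_2$-triple $({\sf e},{\sf h},{\sf f})$ in $\uu(C)=\uu(C^-)$. For any Hermitian space $V$, let $U_C\subset\U(V\oplus C)$ be the unipotent group whose Lie algebra is the sum of the positive eigenspaces of ${\sf h}$. The Bessel coefficient of an automorphic form $\varphi$ on $\U(V\oplus C)$ is
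\[ D_C\varphi(g)=\int_{[U_C]}\varphi(ug)\,\psi(-\tr({\sf f}\log u))\,du,\qquad g\in\U(V)(\A).\]

\begin{prop}\label{P:descent}
Let $\varphi$ be a negative form whose parameter $M$ has depth $r$.
\begin{enumerate}
\item[(a)] If $\varphi$ is a form on $\U(V\oplus C)$, then $D_C\varphi$ is a negative automorphic form on $\U(V)$, possibly zero, with parameter $M^-$.
\item[(b)] If $\varphi$ is a form on $\U(W\oplus C\oplus C^-)=\U(W_r)$, then $D_CD_{C^-}\varphi$ is obtained from $J\varphi$ by a fixed finite sequence of root exchanges.
\end{enumerate}
\end{prop}

The proof is in \S\ref{S:fourier}. A root exchange is the integral transform \eqref{E:exch}. The exchanges in (b) commute with $\U(W)$, and each is a product of invertible local transforms. We say that a representation $\pi'$ as in (a) {\em descends to} an irreducible representation $\sigma$ if $D_C\pi'$ is not orthogonal to $\sigma$. In that case $D_C\pi'$ contains $\sigma$.

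Let $\sigma$ and the list $(\tau_i,b_i)_{i\leq k}$ be as in Proposition \ref{P:whit}, and suppose that $r=\sum_{i\leq k}d_i$ is odd. Choose $C$ of dimension $r$, and put
\[ W^+=W\oplus C,\qquad N^+=\bigoplus_{i\leq k}\tau_i\boxtimes[b_i+1],\qquad N^{++}=\bigoplus_{i\leq k}\tau_i\boxtimes[b_i+2].\]
Both parameters have depth $r$. Applying the local root exchanges of Proposition \ref{P:descent}(b) to $\Lambda_{k,v}$, we get a nonzero continuous map $\cL_v:\cI_{k,v}(s^0)\to\sigma_v$.

\begin{definition}
The {\em local lift} $\sigma_v^+$ is the space of $\sigma_v$-valued functions $g\mapsto\cL_v(gf)$ on $\U(W_v^+)$, with the action by right translation. Here $f$ runs over the vectors of $\cI_{k,v}(s^0)$ which are finite under a fixed maximal compact subgroup of $\U(W_v^+)$.
\end{definition}

Thus $\sigma_v^+$ is constructed from $\sigma_v$, $C_v$ and the pairs $(\tau_{i,v},b_i)$ alone.

\begin{thm}\label{T:lift}
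\begin{enumerate}
\item[(a)] Each $\sigma_v^+$ is nonzero and semisimple, and for almost all $v$ it contains the spherical representation with parameter $N_v^+$. Choose a constituent $\pi'_v$ of each $\sigma_v^+$, equal to this one for almost all $v$. Then $\otimes_v\pi'_v$ is a negative automorphic representation of $\U(W^+)$ with parameter $N^+$, and it descends to $\sigma$.
\item[(b)] If $\sigma$ is cuspidal, then every irreducible negative representation of $\U(W^+)$ which has parameter $N^+$ and descends to $\sigma$ is of this form.
\end{enumerate}
\end{thm}

\begin{proof}
(a) By \eqref{E:lambda}, the forms $\cR f$ have parameter $N^{++}$. Let $\Pi$ be the span of the functions $D_{C^-}\cR(\otimes f_v)$, with $f_v$ as in the definition. By Proposition \ref{P:descent}(a), $\Pi$ consists of negative forms on $\U(W^+)$ with parameter $N^+$. In particular it is semisimple.

Attach to $\varphi'\in\Pi$ the function which sends $g\in\U(W^+)(\A)$ to the projection of $D_C(g\varphi')$ to $\sigma$. By Propositions \ref{P:whit} and \ref{P:descent}(b), the function attached to $D_{C^-}\cR(\otimes f_v)$ is a fixed nonzero multiple of $g\mapsto\otimes_v\cL_v(g_vf_v)$. We thus have an equivariant surjection
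\begin{equation}\label{E:surj}\Pi\longrightarrow{\bigotimes}'_v\,\sigma_v^+,\end{equation}
where the product is restricted with respect to the images $\xi_v$ of the spherical sections. A summand of $\Pi$ has nonzero image exactly when it descends to $\sigma$. So the right side is semisimple, and its constituents are these summands. The same then holds for each $\sigma_v^+$ as regards semisimplicity.

Choose for every $v$ an irreducible quotient of $\sigma_v^+$, in which $\xi_v$ survives for almost all $v$. The product of these quotients is a constituent of $\Pi$, so almost all of them are the spherical representations with parameter $N_v^+$. Any product $\otimes\pi'_v$ as in the statement is therefore a constituent of the right side of \eqref{E:surj}. This proves (a).

(b) Let $\pi'$ be such a representation. It suffices to show that $\pi'\subset\Pi$. Apply (a) to $\pi'$, the list $(\tau_i,b_i+1)$ and the space $C^-$; condition \eqref{E:star} is empty here. We get an irreducible negative representation $\rho$ of $\U(W_r)$ which has parameter $N^{++}$ and descends to $\pi'$. If $\rho$ lies in the image of $\cR$, then $\pi'$ is not orthogonal to $\Pi$, and we are done.

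Now $D_CD_{C^-}\rho$ is not orthogonal to $\sigma$, so neither is $J\rho$, by Proposition \ref{P:descent}(b). Let $\cX$ be the module of automorphic forms on $\GL_r(\A_E)$ obtained by pairing the constant terms of $\rho$ along $P_r$ with vectors of $\sigma$. It has a nonzero Whittaker coefficient, and by \eqref{E:lambda} its cuspidal support is $\{\tau_i^{-s_i^0}\}_{i\leq k}$. We claim that it has a nonzero cuspidal component in the order
\begin{equation}\label{E:order}\tau_k^{-s_k^0}\otimes\cdots\otimes\tau_1^{-s_1^0}.\end{equation}

Fix a finite place $w$ of $E$. Call an order {\em generic} if the module of cuspidal components of $\cX$ in that order has nonzero Whittaker coinvariants at $w$. Since $\cX$ embeds in the sum of these modules, some order is generic. Suppose that $\tau^x,\tau'^y$ are adjacent in a generic order, with $x\leq y$. Consider an automorphic form on a general linear group with support $\{\tau^x,\tau'^y\}$ and with no component in the order $\tau'^y\otimes\tau^x$.
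\begin{itemize}
\item If $x<y$, it is square-integrable modulo the center and is not cuspidal. It is therefore non-generic at $w$ \cite{MW1}.
\item If $x=y$, then $\tau\not\cong\tau'$. By \cite{Fr}, the form is a sum of derivatives of Eisenstein series at a point where these are holomorphic and the intertwining operator is invertible. So the form is zero.
\end{itemize}
Apply this to the constant term of $\cX$ in which the two blocks are merged. As the Whittaker functor is exact, the order with $\tau^x$ and $\tau'^y$ interchanged is again generic. Such interchanges lead to \eqref{E:order}, which proves the claim.

Since $\sigma$ is cuspidal, the exponents of $\rho$ are exactly the $\tau_i^{-s_i^0}$. Taking constant terms one block at a time, we find irreducible negative representations $\rho=\rho_k,\rho_{k-1},\dots,\rho_0=\sigma$ such that the constant term of $\rho_t$ has a nonzero component along $\tau_t^{-s_t^0}\otimes\rho_{t-1}$. The exponents of $\rho_t$ are the $\tau_i^{-s_i^0}$ with $i\leq t$, and $s_i^0\geq s_t^0$ for these. By Lemma \ref{L:adj}, $\rho_t$ is not orthogonal to $R(\rho_{t-1})$, and so is contained in it. Hence $\rho$ lies in the image of $\cR$.
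\end{proof}

\section{The Global Theorem}\label{S:global}

We return to the setting of Theorem \ref{T:main}. Write $I=A\sqcup B$, where $n_i=m_i+1$ on $A$ and $m_i=n_i+1$ on $B$. Because $M$ and $N$ are discrete, the pairs $(\tau_i,m_i)$ are distinct, even when $m_i=0$, and so are the pairs $(\tau_i,n_i)$. Put $a=\sum_{i\in A}d_i$. Then $\sum_{i\in B}d_i=a-1$ and $r=2a-1$. Moreover $V_a=W\oplus C$, with $C$ of dimension $r$ and Witt index $a-1$. We arrange the pairs $(\tau_i,n_i)_{i\in I}$ in a list, and use this list and this space $C$ to form the local lifts $\sigma_v^+$.

Number $A=\{1,\dots,p\}$ so that $m_1\geq\dots\geq m_p$. In this section we write $s_i^0=(m_i+1)/2$ for $i\in A$. Let $M_t$ be obtained from $M$ by replacing $[m_i]$ with $[m_i+2]$ for $1\leq i\leq t$. Thus $M_0=M$ and $M_p=N^+$.

\begin{definition}\label{D:coupled}
The pair $(\pi_v,\sigma_v)$ is {\em coupled} if there are irreducible representations $\pi_v=\pi_{0,v},\pi_{1,v},\dots,\pi_{p,v}$ such that:
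\begin{itemize}
\item for $1\leq t\leq p$, the operator $\cN_v(s)$ on $\tau_{t,v}^s\rtimes\pi_{t-1,v}$, normalized as in \eqref{E:norm} by $c_v(s,\tau_t,M_{t-1})$, is holomorphic at $s_t^0$, and $\pi_{t,v}$ is a constituent of its image there;
\item $\pi_{p,v}$ is a constituent of $\sigma_v^+$.
\end{itemize}
\end{definition}

Let $E(f,s)$ be the Eisenstein series on $\U(V_a)$ attached to $\tau_p^{s_p}\times\cdots\times\tau_1^{s_1}\rtimes\pi$. The image of its iterated residue $\cR$ is the sum of the last terms of the chains
\begin{equation}\label{E:chain}\pi=\pi_0,\ \pi_1,\ \dots,\ \pi_p,\qquad\pi_t\subset R(\pi_{t-1})\text{ irreducible},\end{equation}
and $\pi_t$ has parameter $M_t$.

Proposition \ref{P:step} applies at every step of such a chain. Indeed, the exponents of $\pi_{t-1}$ are the $\tau_i^{-s_i^0}$ with $i<t$. Also, a summand $\tau_t\boxtimes[m_t+2]$ of $M_{t-1}$ could only come from an index $j\in B$, and then $\tau_t\boxtimes[n_t]$ would occur twice in $N$. The summands of $M_{t-1}$ of length $m_t+1$ are those with $j\in B$ and $m_j=m_t+1$. So the L-values met in the $p$ steps are exactly those of the special pairs.

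For $\varphi\in\sigma$, consider the zeta integral
\[ Z(f,\varphi,s)=\int_{[\U(W)]}D_CE(f,s)(g)\,\overline{\varphi(g)}\,dg.\]
It was introduced for orthogonal groups in \cite{GPR}. For unitary groups we use the following results of Jiang and Zhang; see \cite[\S\S3--4]{JZ1} and \cite[\S4]{JZ2}, where ours is the case $j=\ell+1$.

The integral unfolds to an integral over the open orbit of $\U(W)\ltimes U_C$ on $P_a\backslash\U(V_a)$. The integrand is the period $\cP$, applied to the Whittaker coefficient of the section along $\GL_a$ and to a translate of $\varphi$. In particular $Z$ vanishes identically if $\cP=0$. For pure tensors and large $S$ one has $Z=\zeta^S(s)Z_S(f,\varphi,s)$, where $Z_S$ is the same integral taken over the places in $S$, with Jacquet integrals in place of the Whittaker coefficient, and
\begin{multline*}
\zeta(s)=\prod_{i\leq p}\Big(\frac{L(s_i+1/2,\tau_i\times N^\vee)}{L(s_i+1,\tau_i\times M^\vee)\,L(2s_i+1,\tau_i,\As^{(-1)^n})}\\ \times\prod_{j<i}\frac1{L_{ij}(1+s_i+s_j)\,L_{ij}(1+s_i-s_j)}\Big).
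\end{multline*}
The references use one complex variable and a unitary isobaric sum. The formula above follows on twisting the $\tau_i$ by imaginary powers of $|\det|$ and continuing analytically. The factors $L_{ij}(1+s_i-s_j)$ come from the Whittaker coefficient of the Eisenstein series on $\GL_a$.

\begin{lemma}\label{L:RS}
We have $\cP\neq0$ if and only if there is a chain \eqref{E:chain} in which $\pi_p$ descends to $\sigma$.
\end{lemma}

\begin{proof}
Since $\varphi$ is rapidly decreasing, $\lim z_1\cdots z_pZ(f,\varphi,s)=\langle D_C\cR f,\varphi\rangle$. This holds for smooth sections as well as $K$-finite ones \cite{La}. If a chain as in the statement exists, then $Z$ is not identically zero, and so $\cP\neq0$.

Conversely, suppose that $\cP\neq0$. From \eqref{E:rel} we get
\[ \frac{L(s_i+1/2,\tau_i\times N^\vee)}{L(s_i+1,\tau_i\times M^\vee)}=\frac{\prod_{j\in A}L_{ij}(1+s_i-s_j^0)}{\prod_{j\in B}L_{ij}(1+s_i+n_j/2)}.\]
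When we set $s_j=s_j^0$ for $j<i$, the terms with $j<i$ in this numerator cancel in the $i$-th factor of $\zeta$. What remains is $\prod_{j=i}^pL_{ij}(1+s_i-s_j^0)$, times L-functions whose arguments exceed $1$ at $s_i^0$. This has a simple pole, from $j=i$, and its local factors are finite and nonzero. Hence $\lim z_1\cdots z_p\zeta^S(s)\neq0$.

At the places in $S$, take sections supported in a small compact subset of the open orbit. Jacquet integrals are entire and are nonzero functionals at every point. So $Z_S$ is entire, and the sections can be chosen to make it nonzero at $s^0$. Then $\langle D_C\cR f,\varphi\rangle\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Suppose that $\cP\ne0$, and take a chain as in Lemma \ref{L:RS}. By Proposition \ref{P:step}, condition (1) holds, and the local components of the chain satisfy the first requirement of Definition \ref{D:coupled}. By Theorem \ref{T:lift}(b), they satisfy the second.

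Suppose conversely that (1) and (2) hold. For $v$ in a large finite set $S$, choose $\pi_{t,v}$ as in Definition \ref{D:coupled}. For $v\notin S$, let $\pi_{t,v}$ be the spherical representation with parameter $M_{t,v}$; note that $\cN_v(s)$ preserves the spherical vector. By Proposition \ref{P:step} and induction on $t$, the representations $\pi_t=\otimes_v\pi_{t,v}$ are realized as a chain \eqref{E:chain}. By Theorem \ref{T:lift}(a), $\pi_p$ also has a realization in the discrete spectrum which descends to $\sigma$. The two realizations coincide by (C2). Lemma \ref{L:RS} now gives $\cP\neq0$.
\end{proof}

\section{Split and Unramified Places}\label{S:good}

Call a place $v$ {\em good} in either of the following cases:
\begin{itemize}
\item $v$ splits in $E$;
\item $v$ is finite and unramified in $E$, its residue characteristic exceeds $10n+6$, the spaces $V_v$ and $W_v$ have selfdual lattices, and $\pi_v$, $\sigma_v$ and all $\tau_{i,v}$ are spherical.
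\end{itemize}

\begin{prop}
Theorem \ref{T:main} remains true if condition (2) is imposed only at the places which are not good. In particular, if all places are good, then $\cP\neq0$ if and only if (1) holds.
\end{prop}

\begin{proof}
We repeat the last part of the preceding proof. At a good place, we take for $\pi_{t,v}$ the representation with the L-parameter attached to $M_{t,v}$, spherical if $v$ is not split. At each step $\cN_v(s)$ is holomorphic at $s_t^0$, by Proposition \ref{P:step}(a). We must check that its image contains $\pi_{t,v}$, and that $\sigma_v^+$ contains $\pi_{p,v}$.

Let $v$ be split. By (C3), it is enough to see that $\cN_v(s_t^0)\neq0$. The long normalized intertwining operator on the standard module of $\pi_{t,v}$ is nonzero. By multiplicativity of normalized operators on general linear groups \cite{MW1}, it is the composite of $\cN_v(s_t^0)$ with operators which move a larger exponent to the right of a smaller or equal one. The latter are holomorphic, so $\cN_v(s_t^0)\ne0$.

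Let $v$ be non-split. The first assertion follows by considering the spherical vector. For the second, recall that all principal triples in $\uu(C_v)$ are conjugate. We may therefore rescale ${\sf f}$ and $\psi_v$ and choose a selfdual lattice so that $\psi_v$ is unramified and the triple is integral. By the local version of \eqref{E:kappa}, $\Lambda_{k,v}$ is nonzero on the spherical section. The residue characteristic exceeds $2\dim W_r$, so the groups and perfect pairings of \S\ref{S:fourier} are defined over the ring of integers. The root exchanges then preserve the value on the spherical section. So $\sigma_v^+$ has a spherical constituent, and this is $\pi_{p,v}$ by Theorem \ref{T:lift}(a) and (C3).
\end{proof}

\section{A Low Rank Example}\label{S:example}

We now show that local distinction is not enough. Periods of the following kind were studied by theta correspondence in \cite{GeRS}; our purpose is only to compare the two local conditions.

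Let $\U(W)$ be quasi-split of degree $3$. Let $\chi_1,\chi_2$ be distinct nontrivial characters of $\A_E^\times/E^\times\A^\times$, and let $\sigma$ be the globally generic cuspidal representation with parameter
\[ N=1\oplus\chi_1\oplus\chi_2.\]
Its standard L-function has a pole at $s=1$. So $\sigma$ has a nonzero period over $\U(V^0)$, where $V^0\subset W$ is a hyperbolic plane \cite{GeRS}.

Choose two inert places $v_1,v_2$ at which all the data are unramified. Let $V\subset W$ be a plane which is anisotropic at $v_1$ and $v_2$ and is isometric to $V^0$ at all other places. The trivial representation $\pi$ of the anisotropic group $\U(V)$ is cuspidal, with parameter $M=1\boxtimes[2]$. The pair $(M,N)$ is relevant. It has no special pairs, so the condition on L-values holds.

At $v=v_1,v_2$, the characters $\chi_{i,v}$ are unramified and trivial on $F_v^\times$, hence trivial. Thus $\sigma_v$ is the irreducible principal series induced from the trivial character. The compact group $\U(V_v)$ acts transitively on the isotropic lines of $W_v$, so it fixes a nonzero vector of $\sigma_v$. At the other places, the period over $\U(V^0)$ supplies an invariant functional. Hence $\Hom_{\U(V_v)}(\sigma_v,\pi_v)\neq0$ for all $v$.

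However, the pair is not coupled at $v=v_1$. As $\pi_v$ is tempered, the operator $\cM_v(s)$ on $\chi_{1,v}^s\rtimes\pi_v$ is holomorphic at $s=1/2$. Its normalizing factor contains $L_v(s-1/2,\chi_1)$, and has a pole there. So $\cN_v(1/2)=0$. By Theorem \ref{T:main} we have $\cP=0$, although all three conditions of \cite[Conjecture 9.1]{GGP2} are satisfied.

\section{Fourier Coefficients}\label{S:fourier}

In this section we prove Proposition \ref{P:descent}. Let $\g$ be the Lie algebra of a unitary group, with the trace form. Let $\uu\subset\g$ be the Lie algebra of a unipotent group $U$, and let $x\in\g$ be orthogonal to $[\uu,\uu]$. Put $\psi_x(u)=\psi(\tr(x\log u))$ and
\[ \cF(\uu,x)\varphi(g)=\int_{[U]}\varphi(ug)\psi_x(u)^{-1}du.\]

\begin{lemma}\label{L:van}
Let $\varphi$ be square-integrable, with a parameter of depth at most $r$. Suppose that $X^r\neq0$ for every $X\in x+\uu^\perp$, over every extension of $F$. Then $\cF(\uu,x)\varphi=0$.
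\end{lemma}

\begin{proof}
At an unramified split place, the local component is a representation of a general linear group induced from a character of a parabolic subgroup $Q$ with at most $r$ blocks. Suppose that it has a nonzero $(U,\psi_x)$-equivariant functional. By the localization principle \cite[\S6]{BZ}, $\psi_x$ is trivial on $U\cap Q'$ for some conjugate $Q'$ of $Q$. This means that $x+\uu^\perp$ meets the nilradical of the Lie algebra of $Q'$. But every element of that nilradical satisfies $X^r=0$.
\end{proof}

Next we recall root exchange; see \cite[\S7.1]{GRS} and \cite{GGS}. Suppose that $\uu^++\uu^-$ is the Lie algebra of a unipotent group, with derived algebra contained in $\uu_0=\uu^+\cap\uu^-$. Suppose that the form $\tr(x[\,\cdot\,,\cdot\,])$ vanishes on $\uu^+$ and on $\uu^-$, and pairs $\uu^+/\uu_0$ perfectly with $\uu^-/\uu_0$. Then
\begin{equation}\label{E:exch}
\cF(\uu^-,x)\varphi(g)=\int_{U_0(\A)\backslash U^-(\A)}\cF(\uu^+,x)\varphi(yg)\,\psi_x(y)^{-1}dy.
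\end{equation}
The same formula over $F_v$ turns continuous $(U^+,\psi_x)$-equivariant functionals on a smooth representation of moderate growth into $(U^-,\psi_x)$-equivariant ones. The integrand is a Schwartz function, and the transform is bijective by Fourier inversion. When all the data are unramified, it preserves the value on a spherical vector.

\begin{lemma}\label{L:deform}
Let $\g=\uu(\mathcal C\oplus V)$. Let $({\sf e},{\sf h},{\sf f})$ be a triple in $\uu(\mathcal C)$ such that all Jordan blocks of ${\sf f}$ on $\mathcal C$ have the same odd size $r$. Let $Z\in\g$ be diagonalizable with integer eigenvalues, commute with the triple, and preserve $\mathcal C$ and $V$. Let $\nn'$ be the sum of the positive eigenspaces of $Z$ in $\uu(V)$. For $t>0$, let $\uu_t$ be the sum of $\nn'$ and of the eigenspaces of ${\sf h}+tZ$ with eigenvalue $>1$.

If $\varphi$ is square-integrable of depth at most $r$, then $\cF(\uu_t,{\sf f})\varphi$ for small $t$ is obtained from $\cF(\uu_t,{\sf f})\varphi$ for large $t$ by root exchanges.
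\end{lemma}

\begin{proof}
The space $\uu_t$ changes at finitely many values of $t$. Fix one, and grade $\g$ by ${\sf h}+tZ$. Since ${\sf h}$ has even eigenvalues, $\g_1=\g_1^+\oplus\g_1^-$ according to the sign of $Z$. Both summands are isotropic for $\tr({\sf f}[\,\cdot\,,\cdot\,])$. The radical $\ww$ of this form on $\g_1$ is the centralizer of ${\sf f}$ in $\g_1$. It lies in $\g_1^+$, because ${\sf h}\leq0$ on the centralizer of ${\sf f}$. Now
\[ \uu_{t\pm\varepsilon}=\nn'+\g_{>1}+\g_1^\pm.\]
So $\uu^+=\uu_{t+\varepsilon}$ and $\uu^-=\uu_{t-\varepsilon}+\ww$ are related by a root exchange. It remains to prove that $\cF(\uu_{t-\varepsilon},{\sf f})\varphi=\cF(\uu^-,{\sf f})\varphi$.

Write $\ww=(\ww\cap\nn')\oplus\ww_1$, where $\ww_1$ has no component in $\uu(V)$. By Fourier expansion along $\ww_1$, the difference of the two sides is a sum of coefficients $\cF(\uu^-,{\sf f}+x)\varphi$, with $x\in\g_{-1}$ not orthogonal to $\ww_1$. We show that these vanish by Lemma \ref{L:van}.

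Let $X\in{\sf f}+x+(\uu^-)^\perp$, and enlarge the field so that $\g$ is a matrix algebra. Then $X$ is the sum of ${\sf f}$, an element $y\in\g_{-1}$ and terms of degree $>-1$. Moreover $\tr(yw)\neq0$ for some $w\in\ww_1$. The component of $X^r$ of degree $1-2r$ is
\[ Y=\sum_{j=0}^{r-1}{\sf f}^{\,j}y\,{\sf f}^{\,r-1-j}.\]
Each block of $w$ commutes with ${\sf f}$ and has $\mathcal C$ as its source or its target. The identity of $\mathcal C$ has the form $\sum_j{\sf f}^{\,r-1-j}u\,{\sf f}^{\,j}$: in each Jordan block, let $u$ send the last basis vector to the first and kill the others. Hence $w=\sum_j{\sf f}^{\,r-1-j}u'{\sf f}^{\,j}$ for some matrix $u'$. Then $\tr(Yu')=\tr(yw)\neq0$, and so $X^r\neq0$.
\end{proof}

The same proof applies to twisted Jacquet modules at an unramified split place, where $Z$ need only be defined over $F_v$.

\begin{proof}[Proof of Proposition \ref{P:descent}(a)]
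We first compute the constant terms of $D_C\varphi$. Let $Y,Y^*\subset V$ be dual isotropic subspaces of dimension $a$. Let $Z$ be $1$ on $Y$, $-1$ on $Y^*$ and $0$ on their orthogonal complement, and apply Lemma \ref{L:deform} with $\mathcal C=C$. For small $t$ the coefficient is $(D_C\varphi)_{P_a}$, and for large $t$ it is $D_C(\varphi_{P_a})$.

The exchanges integrate over $l$ copies of $Y^*$, so they commute with $\GL(Y)$ up to the factor $|\det|^{-l}$. The square roots of the modulus characters of $P_a$ in the two unitary groups differ by $|\det|^{r/2}$. So a part of $\varphi_{P_a}$ with linear support $\{\tau_j^{x_j}\}$ contributes to $(D_C\varphi)_{P_a}$ a function which is an automorphic form along $\GL(Y)$, with support $\{\tau_j^{x_j+1/2}\}$.

If some $x_j$ equals $-1/2$, then by \eqref{E:lambda} this part has depth less than $r$ on the unitary factor. Every $X\in{\sf f}+({\rm Lie}\,U_C)^\perp$ has $X^{r-1}\neq0$, since the lowest component of $X^{r-1}$ is ${\sf f}^{\,r-1}$. So $D_C$ kills this part, by Lemma \ref{L:van}. Therefore all exponents of $D_C\varphi$ are negative.

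Next let $v$ be a split place at which all the data are unramified. The local component of $\varphi$ is an irreducible product $\chi_1(\det_{c_1})\times\cdots\times\chi_r(\det_{c_r})$. Apply the local form of Lemma \ref{L:deform}, with $Z$ the projector onto $C_v$. It identifies the twisted Jacquet module attached to $D_C$ with the Whittaker coinvariants along $\GL_r$ of the unnormalized Jacquet module for the stabilizer of $C_v$, twisted by $|\det|^l$. By the geometric lemma, this is
\[ |\det|^{\,l-r/2+1/2}\otimes\big(\chi_1({\det}_{c_1-1})\times\cdots\times\chi_r({\det}_{c_r-1})\big).\]
The twist is trivial, and we obtain the irreducible representation with parameter $M_v^-$. So $D_C\varphi$ is a Hecke eigenfunction at these places, with the eigenvalues given by $M^-$.

The function $D_C\varphi$ has uniform moderate growth, and we must show that it is finite under the center $\mathfrak z$ of the enveloping algebra. Along the linear factors, its cuspidal components are automorphic forms with finitely many supports. Along the unitary factor they expand in cuspidal representations, whose Satake parameters at almost all split places are determined by $M^-$ and the linear support. By (C4) and (C3), only finitely many infinitesimal characters occur. So an ideal of finite codimension in $\mathfrak z$ kills all the cuspidal components, and hence kills $D_C\varphi$ \cite[I.3]{MW2}. Thus $D_C\varphi$ is a negative automorphic form, and its parameter is $M^-$ by (C4).
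\end{proof}

\begin{proof}[Proof of Proposition \ref{P:descent}(b)]
Put $C_1=C^-$ and $C_2=C$. Let ${\sf h}_i,{\sf f}_i$ be the elements of the triple acting on $C_i$, and now write ${\sf h}={\sf h}_1+{\sf h}_2$ and ${\sf f}={\sf f}_1+{\sf f}_2$. Let $\nn_i$ be the ${\sf h}_i$-positive part of $\uu(C_i\oplus W)$. Give $\g$ the bigrading by the eigenvalues $(\alpha,\beta)$ of $({\sf h}_1/2,{\sf h}_2/2)$. The summand $\Hom(C_2,C_1)$ of $\g$ is a sum of $E$-lines $\mm_{\alpha,\beta}$ with $|\alpha|,|\beta|\leq l$. For $t\geq1$, put
\[ \vv_t=\nn_1+\nn_2+\sum_{t\alpha+\beta>t/2}\mm_{\alpha,\beta}.\]
For large $t$ we have $\cF(\vv_t,{\sf f})=D_CD_{C^-}$, while $\vv_1$ is the ${\sf h}$-positive part of $\g$.

Fix $t>1$, and let $\mm$ be the sum of the $\mm_{\alpha,\beta}$ with $t\alpha+\beta\geq t/2$. Adding the values of $t\alpha+\beta$, one sees the following.
\begin{itemize}
\item The brackets $[\nn_1,\nn_2]$ and $[\nn_i,\mm]$ lie in $\vv_t$ and are orthogonal to ${\sf f}$.
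\item The bracket $[\mm,\mm]$ lies in $\nn_1+\nn_2$ and is orthogonal to ${\sf f}_2$.
\item The form $\tr({\sf f}_1[\,\cdot\,,\cdot\,])$ on $\mm$ only pairs points $(\alpha,\beta)$ and $(1-\alpha,-\beta)$ of the line $t\alpha+\beta=t/2$.
\end{itemize}
A point of the square on this line has $\alpha>-l$. So its partner also lies in the square, and the two lines are perfectly paired. As $t$ increases, the points with $\alpha\geq1$ enter the sum and their partners leave it. Hence $\vv_{t-\varepsilon}$ and $\vv_{t+\varepsilon}$ are related by a root exchange, and $D_CD_{C^-}$ is obtained from $\cF(\vv_1,{\sf f})$ by root exchanges.

Finally, apply Lemma \ref{L:deform} to $\mathcal C=C_1\oplus C_2$, with $Z$ equal to $1$ on the diagonal, $-1$ on the antidiagonal and $0$ on $W$. For small $t$ we have $\uu_t=\vv_1$. The diagonal is isotropic of dimension $r$ and ${\sf f}$ is regular on it, so for large $t$ the coefficient is $J$.
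\end{proof}

\section{Intertwining Operators}\label{S:inter}

In this section we deduce Proposition \ref{P:step}(a) from Proposition \ref{P:whit}. We fix $v$ and drop it from the notation. We need two facts about general linear groups.
\begin{itemize}
\item[(W1)] Call a product of essentially square-integrable representations {\em dominant} if its exponents are non-increasing. The map from a dominant product to its Whittaker functions is injective \cite{JS,Ja}.
\item[(W2)] Let $\delta,\delta'$ be square-integrable. Up to an invertible factor, the standard operator $\delta^x\times\delta'^{x'}\to\delta'^{x'}\times\delta^x$ multiplies Jacquet integrals by $L(y,\delta\times\delta'^\vee)/L(1-y,\delta^\vee\times\delta')$, where $y=x-x'$ \cite{Sh}.
\end{itemize}

Form a list from $(\tau,b)$ and the nonzero summands of $N$, in which $(\tau,b)$ has index $t$ and $b_j>b$ for $j<t$. This list satisfies \eqref{E:star}. Let $e_0$ be the order of the pole at $s_0$ of the local factor
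\[ \prod_{j<t}L(1+s-s_j^0,\tau\times\tau_j^\vee).\]
It is also the order of the pole of the local factor $c(s,\tau,N)$. Suppose that $\cM(s)$ has a pole of order $e$ at $s_0$, with leading coefficient $\cM^*$. We must prove that $e\leq e_0$.

\vskip 5pt
\noindent{\bf Step 1.} Write $s'=(s_1,\dots,s_{t-1})$. Let $X(s')$ be the product of the essentially square-integrable factors of $\tau_1^{-s_1},\dots,\tau_{t-1}^{-s_{t-1}}$, arranged so that its value $X$ at $s'^0$ is dominant. Rearranging the factors by a suitably scaled intertwining operator, we can write $\Lambda_{t-1}(s')$ as a meromorphic family of intertwining maps
\[ \iota(s'):\cI_{t-1}(s')\longrightarrow X(s')\rtimes\sigma,\]
followed by the Jacquet integral of $X(s')$. By (W1), $\iota(s')$ has the same order $\nu$ as $\Lambda_{t-1}(s')$, which is $0$. Let $\sigma_1\neq0$ be the image of $\lim\iota(s')$ in $X\rtimes\sigma$.

The map $\Lambda_t(s',s)$ is the composite of $\iota(s')$, the operator moving $\tau^s$ past $X(s')$, the operator $\cM(s)$, and the Jacquet integral of $X(s')\times\tau^{-s}$. The second of these converges near $(s'^0,s_0)$, because the exponents of $\tau^{s_0}$ are positive and those of $X$ are negative. We may therefore specialize $s'$ to $s'^0$. Write
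\[ h(s):\tau^s\rtimes\sigma_1\longrightarrow X\times\tau^s\rtimes\sigma\]
for the second operator. By Proposition \ref{P:whit}, the Whittaker functions along $X\times\tau^{-s}$ of $\cM(s)h(s)f$ are holomorphic at $s_0$, for every $f$.

\vskip 5pt
\noindent{\bf Step 2.} We claim that $\cM^*h(s_0)\neq0$. Evaluate at the identity and apply a suitable functional on $X$. This gives a nonzero $\U(W)$-equivariant map $\eta:\sigma_1\to\sigma$, necessarily with dense image. The same operation sends $h(s_0)f$ to a vector $\bar f$ of $\tau^{s_0}\rtimes\sigma$. It suffices to show that these vectors are dense.

Let $Y$ be the isotropic space on whose linear group $X$ lives. View $f$ as a section over the variety of isotropic $d$-spaces, and let $\Omega$ be the locally closed set of those which lie in $Y^\perp$ and meet $Y$ trivially. Then $\Omega$ is an affine bundle over the variety of isotropic $d$-spaces in $Y^\perp/Y=W_d$, and $\bar f$ is the integral of $\eta\circ f$ along the fibres. Every smooth compactly supported section over $\Omega$ is the restriction of some $f$. This gives the required density.

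\vskip 5pt
\noindent{\bf Step 3.} By Steps 1 and 2, we obtain from $(s-s_0)^e\cM(s)h(s)f$ a holomorphic section $\xi(s)$ of $X\times\tau^{-s}$ such that $\xi(s_0)\neq0$ and the Whittaker function of $\xi(s)$ vanishes to order at least $e$ at $s_0$.

Let $X'(s)$ be a rearrangement of $X\times\tau^{-s}$ which is dominant at $s_0$, factors with equal exponents being left in their order. The standard operator $\mathcal B(s):X'(s)\to X\times\tau^{-s}$ converges near $s_0$, and is invertible for generic $s$. By (W2), it multiplies Whittaker functions by a scalar with a zero of order at most $e_0$ at $s_0$. Indeed, the factors $L(y)$ are finite because $y>0$, and the factors $L(1-y)$ are among those which define $e_0$.

Suppose that $e>e_0$. Then the Whittaker function of the meromorphic section $\mathcal B(s)^{-1}\xi(s)$ vanishes at $s_0$. By (W1), applied to its leading coefficient, this section itself vanishes at $s_0$. Applying $\mathcal B(s)$, we get $\xi(s_0)=0$, a contradiction. So $e\leq e_0$. This proves Proposition \ref{P:step}(a), and completes the proof of Theorem \ref{T:main}.

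\end{document}
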